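# Sharp community recovery in network vector autoregressions with signed weights

Claude

*Autonomous unpublished manuscript*

## Abstract

Large panels of time series are often modelled by a vector autoregression whose coefficient matrix is the weighted adjacency matrix of an unobserved stochastic block model. Existing guarantees for recovering the blocks need at least as many observations $T$ as series $N$, which excludes the regime for which such models were designed. We show that a sample size of order $\sqrt N$ is enough when the weights take both signs, on the scale at which each series is predictable from the past of the others. A polynomial-time estimator, built from entrywise products of sample autocovariances, misclassifies a fraction at most $\exp\{-(1+o(1))DT^2/(16N)\}$ of the series. The constant $D$ is given by a Lyapunov equation whose size is the number of blocks. The bound holds for any fixed number of blocks, general weight distributions and average degrees down to $N^{1/2+\varepsilon}$. For Gaussian coefficients no estimator does better. Consequently $T=4\sqrt{N\log N/D}$ is the sharp minimax threshold for exact recovery. At this sample size the coefficients cannot be estimated, and the leading eigenvectors of the sample covariance matrix are asymptotically pure noise.

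## 1 Introduction

A vector autoregression (VAR) for $N$ series has $N^2$ coefficients, and least squares requires $T>N$ observations. A common remedy is to suppose that the series form groups which interact mainly internally. The Network Informed Restricted VAR (NIRVAR) of Martin et al. (2024) takes the coefficient matrix to be $\Phi=A\odot\tilde\Phi$, where $A$ is an unobserved directed stochastic block model (SBM) and $\tilde\Phi$ is a matrix of weights. Its estimator clusters the series first and then fits the within-group coefficients. This order of operations is most useful if the groups can be found well before the full VAR can be fitted. The basic question is therefore how long a panel must be observed before its groups can be recovered.

The answer depends on the scale of the weights. On a dense graph with positive weights of comparable size, stability forces entries of order $1/N$. Away from a unit root, the past then explains only a share $O(1/N)$ of the variance of a typical series. Weights of both signs can be as large as $N^{-1/2}$ without loss of stability, and the past then explains a constant share. This is the dense regime in which free within-group coefficients matter for forecasting. Here the communities need not produce any low-rank component of $\Phi$, because they can be encoded entirely in the sizes of its entries.

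This paper determines the minimax sample size in the signed regime, including the constant. For an explicit $D>0$ we prove the following.

1. The communities can be estimated consistently if and only if $T^2/N\to\infty$.
2. The optimal misclassification rate is $\exp\{-(1+o(1))DT^2/(16N)\}$.
3. Exact recovery has a sharp threshold at $T_*=4\sqrt{N\log N/D}$.

The upper bounds are attained in polynomial time, without knowledge of any parameter except the number of blocks. The lower bounds are proved for Gaussian coefficients, which are thus least favourable among all weighted SBMs with the same second moments.

The mechanism can be described informally. For $t\ne u$, the products $X_{i,t}X_{i,u}$ behave, as $(t,u)$ advances to $(t+1,u+1)$, like a VAR with coefficient matrix $\mathbb E(\Phi\odot\Phi)$. This matrix is block constant whatever the signs of the weights. Moreover, $T$ observations supply about $T^2/2$ pairs of times, so the effective sample size is squared.

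Sections 2 and 3 define the graph and the time series. Section 4 constructs the estimator, Section 5 states the main results, and Section 6 discusses their limits. The propositions and the main theorem are proved in the supplementary material.

### 1.1 Related literature

Zhu et al. (2017) and Chen et al. (2023) study network autoregressions with an observed graph. For an unobserved graph, Guðmundsson and Brownlees (2021) cluster the least-squares estimate, which requires $T>N$. The inference theory of Martin et al. (2024) is conditional on the estimated clusters.

The closest work is Martin et al. (2026), who analyse spectral clustering of the sample covariance matrix. For $\Phi$ proportional to the adjacency matrix, they obtain weak recovery when $T\gtrsim N$ up to logarithms, and exact recovery when $T\gtrsim N^2\log^2N$. The guarantees of Chevallier and Ost (2024) for interacting binary chains also need $T$ at least of order $N$. These analyses use the block structure of $\mathbb E\Phi$. We treat a different regime with a different statistic, and our results do not cover their constant-weight model.

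Signed random couplings are standard in neural network theory (Sompolinsky et al., 1988), as are variances that depend on cell type (Aljadeff et al., 2015). Our lower bound starts by integrating out Gaussian couplings, as in Ben Arous and Guionnet (1995) and Moynot and Samuelides (2002). Van Meegen et al. (2021) use this representation to infer coupling parameters. Regression of pairwise products goes back to Haseman and Elston (1972). The fact that a signal's strength can be estimated from about $\sqrt N$ samples is known in linear regression (Dicker, 2014; Kong and Valiant, 2018).

For observed graphs, sharp thresholds and error exponents are due to Abbe et al. (2016) and Zhang and Zhou (2016), among others. We follow the established scheme of spectral initialisation (Lei and Rinaldo, 2015) and iterative refinement (Lu and Zhou, 2016; Gao and Zhang, 2022). The proofs use the cavity method (Mézard et al., 1987), and they iterate a Gaussian matrix inequality in the manner of Bandeira et al. (2025).

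## 2 Background and notation

Fix $K\ge2$, a probability vector $\pi\in(0,1)^K$, and $K\times K$ matrices $M$ and $S$, where $S$ has non-negative entries. Write $\Pi=\mathrm{diag}(\pi)$.

**Definition 2.1 (Weighted SBM).** The labels $z_1,\dots,z_N$ are independent with law $\pi$. Given $z$, the entries of $\Phi\in\mathbb R^{N\times N}$ are independent and satisfy
$$
\mathbb E\Phi_{ij}=M_{z_iz_j}/N,\qquad \mathbb E\Phi_{ij}^2=S_{z_iz_j}/N\qquad(i\ne j).
$$
For some fixed $\delta>0$ and all large $N$, every entry has sub-Gaussian norm at most $N^{-1/4-\delta}$. The *Gaussian case* is $\Phi_{ij}\sim\mathcal N(0,S_{z_iz_j}/N)$ for all $i,j$.

**Remark 1.** Let $A$ be a directed SBM with self-loops and edge probabilities $\alpha_NB_{kl}$, where $d_N=N\alpha_N\ge N^{1/2+\varepsilon}$. Let the weights $\tilde\Phi_{ij}$ be independent, with mean $\mu/d_N$, second moment $s^2/d_N$ and sub-Gaussian norm $O(d_N^{-1/2})$. Then $A\odot\tilde\Phi$ satisfies Definition 2.1 with $M=\mu B$ and $S=s^2B$. The block-diagonal model fitted by the NIRVAR estimator, with centred Gaussian weights, is an instance of the Gaussian case.

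### 2.1 Notation

A prime denotes transposition, $\odot$ the entrywise product, and $A^{\odot2}=A\odot A$. The norm $\|\cdot\|$ is Euclidean or spectral, $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$ are the Frobenius norm and inner product, and $\rho(\cdot)$ is the spectral radius. The matrix $A^\circ$ is $A$ with its diagonal set to zero. We write $e_k$ for standard basis vectors and $\delta_{gh}$ for the Kronecker symbol. The $N\times K$ membership matrix is $Z$, and $N_k$ is the size of community $k$. The loss $\ell(\tilde z,z)$ is the fraction of incorrect labels, minimised over permutations of $[K]=\{1,\dots,K\}$. Limits are taken as $N\to\infty$.

## 3 Model

**Definition 3.1 (Signed NIRVAR model).** Let $(z,\Phi)$ be a weighted SBM with $\rho(M\Pi)<1$ and $\sigma_k^2:=1-(S\pi)_k>0$ for every $k$. We observe $X_1,\dots,X_T$ from the stationary solution of
$$
X_t=\Phi X_{t-1}+\epsilon_t,\qquad \epsilon_t\sim\mathcal N(0,\Sigma),\qquad\Sigma=\mathrm{diag}(\sigma^2_{z_1},\dots,\sigma^2_{z_N}).
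$$
Given $z$, the innovations are independent over time and independent of $\Phi$.

Lemma S1 shows that $\rho(\Phi)<1$ with probability tending to one. On the complementary event the data may be defined arbitrarily. We write $\Gamma_h=\mathbb E(X_{t+h}X_t'\mid z,\Phi)$.

**Remark 2.** The choice of $\sigma_k^2$ gives every series asymptotically unit variance, so the labels cannot be read from marginal variances. The past explains a share $(S\pi)_k$ of the variance in community $k$. If these shares are equal, then $\Sigma$ is a multiple of the identity.

The rows of $S\Pi$ sum to less than one, so the $K\times K$ Lyapunov equation
$$
\Omega=\Pi+\Pi S\,\Omega\,S'\Pi
$$
has a unique solution, which is positive definite. Define
$$
U=S\Omega S',\qquad V=S'\Pi S,\qquad G=U+V,\qquad D=\min_{k\ne l}\,(e_k-e_l)'G(e_k-e_l).
$$
The matrix $U$ measures the information in how a series responds to the panel, and $V$ the information in how it drives the panel. We assume throughout that $D>0$. This holds exactly when no two communities share both their row and their column of $S$.

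## 4 Estimation

If $T>\sqrt N\log N$, we use only the first $\lfloor\sqrt N\log N\rfloor$ observations for clustering. In this section $T$ denotes the number used.

### 4.1 Embedding

Set $m=1+\lceil(T^2/N)^{1/4}\rceil$, $L=\lceil\log^2N\rceil$ and $n=\lfloor T/m\rfloor-2L$. Cut the sample into $m$ consecutive segments of length $\lfloor T/m\rfloor$, and let the window $I_a$ be the middle $n$ times of segment $a$. For $g,h\in\{-1,0,1\}$ define
$$
\hat\Gamma^a_{g,h}=\frac1n\sum_{t\in I_a}X_{t-g}X_{t-h}',\qquad H_{g,h}=\frac1{m(m-1)}\sum_{a\ne b}\hat\Gamma^a_{g,h}\odot\hat\Gamma^b_{g,h},\qquad H_h=H_{0,h}.
$$
Put $\Omega_h=(\Pi S)^h\Omega$ and $\Omega_{-h}=\Omega_h'$ for $h\ge0$, and let $\Theta_h=\Pi^{-1}(\Omega_h-\delta_{h0}\Pi)\Pi^{-1}$.

**Proposition 4.1.** *If $T^2/N\to\infty$, then for all $g,h\in\{-1,0,1\}$,*
$$
\big\|H_{g,h}-\delta_{gh}I-Z\Theta_{h-g}Z'/N\big\|\to0\quad\text{in probability.}
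$$

Thus the entrywise products converge in spectral norm at sample sizes where each sample autocovariance has rank $o(N)$. We embed the series using the $K$ leading left singular vectors of $(H_1\,|\,H_{-1})$, scaled by their singular values.

### 4.2 Clustering

A constant-factor approximation to $K$-means (Kumar et al., 2004), applied to the embedded points, gives an initial membership matrix $\hat Z$. From it we compute, once,
$$
\hat\Pi=\hat Z'\hat Z/N,\qquad\hat\Omega=\hat Z'H_0\hat Z/N,\qquad\hat S=\hat\Pi^{-1}(\hat Z'H_1\hat Z/N)\hat\Omega^{-1},
$$
together with $\hat V=\hat S'\hat\Pi\hat S$ and $\hat G=\hat S\hat\Omega\hat S'+\hat V$. If an inverse does not exist, we keep the initial labels. Otherwise we update all labels simultaneously, $\lceil\log N\rceil$ times, by
$$
\hat z_i\leftarrow\arg\max_k\Big\{\big(H_1^\circ\hat Z\hat S'+H_{-1}^\circ\hat Z\hat S-H_0^\circ\hat Z\hat V\big)_{ik}-\tfrac12\hat G_{kk}\Big\}.\tag{1}
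$$
The output is denoted $\hat z$. The procedure runs in polynomial time and uses only the data and $K$.

### 4.3 Parameter estimation

As in Martin et al. (2024), the coefficients are then fitted by least squares on the whole sample, with $\Phi_{ij}$ restricted to zero whenever $\hat z_i\ne\hat z_j$.

## 5 Asymptotic properties

**Theorem 5.1.** *Suppose that $T^2/N\to\infty$. Put $\theta=DT^2/(16N)$ and fix $\eta\in(0,1)$.*

*(i) In every signed NIRVAR model, $\mathbb P\{\ell(\hat z,z)\le e^{-(1-\eta)\theta}\}\to1$.*

*(ii) In the Gaussian case, if $\limsup\theta/\log N<1$, then every estimator $\tilde z$, even one that knows $S$ and $\pi$, satisfies $\mathbb P\{\ell(\tilde z,z)\ge e^{-(1+\eta)\theta}\}\to1$.*

The exponent does not depend on the block means, the density of the graph or the shape of the weight distribution.

**Corollary 5.2.** *Let $T_*=4\sqrt{N\log N/D}$ and fix $\eta\in(0,1)$.*

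*(i) If $T\ge(1+\eta)T_*$, then $\mathbb P\{\ell(\hat z,z)=0\}\to1$ in every signed NIRVAR model.*

*(ii) In the Gaussian case, if $T\le(1-\eta)T_*$, then $\mathbb P\{\ell(\tilde z,z)=0\}\to0$ for every estimator.*

*(iii) In the Gaussian case, an estimator whose loss tends to zero in probability exists if and only if $T^2/N\to\infty$.*

Part (i) follows because a loss below $1/N$ is zero. For the impossibility statements we may give the estimator extra observations and apply Theorem 5.1(ii). In (ii) we extend the sample to length $(1-\eta)T_*$. In (iii), along a subsequence on which $T^2/N$ is bounded, we extend it so that $\theta\to\infty$ arbitrarily slowly.

For example, take $K$ equally likely, non-interacting groups, in which the past explains a share $a$ of the variance. Then $S=aKI$ and
$$
T_*=\left\{\frac{8(1-a^2)}{Ka^2(2-a^2)}\,N\log N\right\}^{1/2}.
$$

Corollary 5.2 justifies clustering before fitting. Above the threshold, the estimator of Section 4.3 equals, with probability tending to one, the restricted least-squares estimator that knows the partition. This applies in particular when $\max_kN_k+1<T<N$, where the unrestricted VAR cannot be fitted.

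The next proposition shows that two natural alternatives fail on a much longer range of sample sizes.

**Proposition 5.3.** *Consider the Gaussian case with $T=o(N)$.*

*(i) Every estimator $\hat\Phi$, even one that knows $z$, satisfies $\|\hat\Phi-\Phi\|_F^2\ge\{1-o_P(1)\}\|\Phi\|_F^2$.*

*(ii) For fixed $d\le T$, let $\hat U$ contain the $d$ leading eigenvectors of the sample covariance matrix, with random signs. It can be coupled with a standard Gaussian $N\times d$ matrix $\Xi$, independent of $z$, so that $\|\hat U-N^{-1/2}\Xi\|_F\to0$ in probability.*

## 6 Discussion

In a dense network VAR with signed weights, the groups can be learned long before the dynamics. They are recovered exactly from order $\sqrt{N\log N}$ observations, whereas estimating the coefficients takes order $N$.

The converse is a minimax statement. We have not proved that $T_*$ is necessary for each individual non-Gaussian law, such as Bernoulli edges with probabilities strictly between zero and one. We have also not determined when, on the scale $T\asymp\sqrt N$, it first becomes possible to beat random guessing.

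The results assume a fixed number of blocks, a directed graph with degrees above $\sqrt N$, one lag and uncorrelated Gaussian innovations. Common factors would have to be removed before the method is applied to financial or macroeconomic panels. We have not studied its finite-sample performance.

## References

Abbe, E., Bandeira, A. S. and Hall, G. (2016) Exact recovery in the stochastic block model. *IEEE Trans. Inf. Theory*, 62.

Aljadeff, J., Stern, M. and Sharpee, T. (2015) Transition to chaos in random networks with cell-type-specific connectivity. *Phys. Rev. Lett.*, 114.

Bandeira, A. S., Boedihardjo, M. T. and van Handel, R. (2023) Matrix concentration inequalities and free probability. *Invent. Math.*, 234.

Bandeira, A. S., Lucca, K., Nizić-Nikolac, P. and van Handel, R. (2025) Matrix chaos inequalities and chaos of combinatorial type. *Proc. STOC*.

Ben Arous, G. and Guionnet, A. (1995) Large deviations for Langevin spin glass dynamics. *Probab. Theory Relat. Fields*, 102.

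Brailovskaya, T. and van Handel, R. (2024) Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.*, 34.

Chen, E. Y., Fan, J. and Zhu, X. (2023) Community network auto-regression for high-dimensional time series. *J. Econometrics*, 235.

Chevallier, J. and Ost, G. (2024) Community detection for binary graphical models in high dimension. arXiv:2411.15627.

Dicker, L. H. (2014) Variance estimation in high-dimensional linear models. *Biometrika*, 101.

Freedman, D. A. (1975) On tail probabilities for martingales. *Ann. Probab.*, 3.

Gao, C. and Zhang, A. Y. (2022) Iterative algorithm for discrete structure recovery. *Ann. Statist.*, 50.

Guðmundsson, G. S. and Brownlees, C. (2021) Detecting groups in large vector autoregressions. *J. Econometrics*, 225.

Haseman, J. K. and Elston, R. C. (1972) The investigation of linkage between a quantitative trait and a marker locus. *Behav. Genet.*, 2.

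Kong, W. and Valiant, G. (2018) Estimating learnability in the sublinear data regime. arXiv:1805.01626.

Kumar, A., Sabharwal, Y. and Sen, S. (2004) A simple linear time $(1+\varepsilon)$-approximation algorithm for $k$-means clustering in any dimensions. *Proc. FOCS*.

Lei, J. and Rinaldo, A. (2015) Consistency of spectral clustering in stochastic block models. *Ann. Statist.*, 43.

Lu, Y. and Zhou, H. H. (2016) Statistical and computational guarantees of Lloyd's algorithm and its variants. arXiv:1612.02099.

Martin, B., Agterberg, J., Cucuringu, M., Luati, A. and Sanna Passino, F. (2026) Spectral clustering of network time series via the sample covariance matrix. arXiv:2608.02922.

Martin, B., Sanna Passino, F., Cucuringu, M. and Luati, A. (2024) NIRVAR: Network Informed Restricted Vector Autoregression. arXiv:2407.13314.

van Meegen, A., Kühn, T. and Helias, M. (2021) Large-deviation approach to random recurrent neuronal networks: parameter inference and fluctuation-induced transitions. *Phys. Rev. Lett.*, 127.

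Mézard, M., Parisi, G. and Virasoro, M. A. (1987) *Spin Glass Theory and Beyond*. World Scientific.

Moynot, O. and Samuelides, M. (2002) Large deviations and mean-field theory for asymmetric random recurrent neural networks. *Probab. Theory Relat. Fields*, 123.

Sompolinsky, H., Crisanti, A. and Sommers, H. J. (1988) Chaos in random neural networks. *Phys. Rev. Lett.*, 61.

Zhang, A. Y. and Zhou, H. H. (2016) Minimax rates of community detection in stochastic block models. *Ann. Statist.*, 44.

Zhu, X., Pan, R., Li, G., Liu, Y. and Wang, H. (2017) Network vector autoregression. *Ann. Statist.*, 45.

---

# SUPPLEMENTARY MATERIAL

## S1 Theory

### S1.1 Conventions and tools

We condition on labels with $\max_k|N_k/N-\pi_k|\le N^{-1/2}\log N$, an event of probability tending to one. All estimates are uniform over such labels. We may assume $\delta<1/8$. Write
$$
\mathcal S=ZSZ'/N,\qquad\kappa=N^{-1/4-\delta},\qquad\tau=T^2/N.
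$$
Except in Section S1.7 we have $\tau\to\infty$ and $\tau\le\log^2N$. Hence $m\to\infty$, $mn\sim T$, $n/\sqrt N\to\infty$, and both $n$ and $T$ are $N^{1/2+o(1)}$.

Constants $C$ may depend on $K,\pi,M,S,\delta$. An event is *overwhelming* if its complement has probability $O(N^{-c})$ for every $c$. We write $Y\prec y$, or $Y=O_\prec(y)$, if for every $\varepsilon>0$ the event $\|Y\|\le N^\varepsilon y$ is overwhelming, uniformly in all indices.

In Sections S1.2–S1.5 we truncate the entries of $\Phi$ at $\kappa\log N$. This leaves $\Phi$ unchanged overwhelmingly. It alters the first two moments by less than any power of $N^{-1}$, and we suppress these errors. After truncation, $\mathbb E\Phi_{ij}^4\le C\kappa^2N^{-1}\log^2N$ for $i\ne j$.

We use the Hoeffding, Bernstein and Hanson–Wright inequalities and the following results. For a random matrix $Y$ with both dimensions at most $d$, put $\tilde Y=Y-\mathbb EY$ and
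$$
\sigma(Y)^2=\max\{\|\mathbb E\tilde Y\tilde Y^*\|,\|\mathbb E\tilde Y^*\tilde Y\|\},\qquad v(Y)^2=\|\mathrm{Cov}(\mathrm{vec}\,Y)\|.
$$

**(T1) Schur's inequalities.** We have $\|A\odot B\|\le\|A\|\|B\|$. If $A\succeq0$, then $\|A\odot B\|\le\max_iA_{ii}\|B\|$.

**(T2) Triangular truncation.** The lower triangular part of a $d\times d$ matrix $A$, strict or not, has norm at most $C\log(2d)\|A\|$.

**(T3)** (Bandeira et al., 2023, Corollary 2.2.) A centred Gaussian matrix satisfies $\mathbb E\|Y\|\le C\{\sigma(Y)+v(Y)\log^{3/2}d\}$.

**(T4)** (Bandeira et al., 2023, Theorem 2.1; Brailovskaya and van Handel, 2024, Theorem 2.6.) Let $Y$ be a deterministic Hermitian matrix plus a sum of independent centred Hermitian matrices of norm at most $R$. Let $Y_{\rm free}$ be obtained from the Gaussian matrix with the same mean and covariance by replacing independent standard Gaussians with free semicircular elements. With probability at least $1-2de^{-t}$, every eigenvalue of $Y$ is within
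$$
C\{(v\sigma)^{1/2}\log^{3/4}d+vt^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt\}
$$
of the spectrum of $Y_{\rm free}$.

**(T5) Talagrand's convex concentration.** If $w$ has independent coordinates bounded by $b$, then $\|Aw\|\le(\mathbb E\|Aw\|^2)^{1/2}+O_\prec(b\|A\|)$.

**(T6)** (Freedman, 1975.) A martingale $Y$ started at zero, with increments bounded by $b$ and predictable variation $\langle Y\rangle$, satisfies
$$
\mathbb P(|Y|>u,\ \langle Y\rangle\le\bar v)\le2\exp\{-u^2/(2\bar v+2bu/3)\}.
$$

### S1.2 Stability and deletion of a node

**Lemma S1.** *There is $r<1$ such that, overwhelmingly, $\|\Phi^s\|\le Cr^s$ for all $s\ge0$. The same holds after the rows and columns of any one or two nodes are set to zero.*

*Proof.* The diagonal of $\Phi$ has norm $o(1)$, so it can be discarded in the resolvent bounds below. Let $\varsigma_{ij}\le\mathcal S_{ij}$ be the entry variances, with $\varsigma_{ii}=0$. Represent the semicircular elements as $\mathsf c_{ij}+\mathsf c_{ij}^*$, where the creation operators satisfy $\mathsf c_{ij}^*\mathsf c_{i'j'}=\delta_{ii'}\delta_{jj'}$. Up to $O(1/N)$ in norm, $\Phi_{\rm free}=\bar\Phi+\mathsf A+\mathsf B$, where
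$$
\bar\Phi=ZMZ'/N,\qquad\mathsf A=\sum\varsigma_{ij}^{1/2}e_ie_j'\otimes\mathsf c_{ij},\qquad\mathsf B=\sum\varsigma_{ij}^{1/2}e_ie_j'\otimes\mathsf c_{ij}^*.
$$
The relation between the creation operators gives
$$
\mathsf B\mathsf A=0,\qquad\|\bar\Phi\mathsf A\|+\|\mathsf B\bar\Phi\|=O(N^{-1/2}),\qquad\|\mathsf A^s\|^2\le\|(\mathcal S')^s\mathbf 1\|_\infty,\qquad\|\mathsf B^s\|^2\le\|\mathcal S^s\mathbf 1\|_\infty.
$$
Since $\rho(S\Pi)$ and $\rho(M\Pi)$ are below one, the $s$-th powers of $\mathsf A,\bar\Phi,\mathsf B$ have norm at most $Cr_0^s$ for some $r_0<1$. For fixed $s$,
$$
\Phi_{\rm free}^s=\sum_{a+b+c=s}\mathsf A^a\bar\Phi^b\mathsf B^c+o(1).
$$
Fix $r_0<r_1<r<1$. For one large fixed $s$ we obtain $\|\Phi_{\rm free}^s\|\le r_1^s$. Hence $\|(w-\Phi_{\rm free})^{-1}\|\le C$ for all complex $|w|\ge r$.

Apply (T4), with $t=\log^2N$, to the Hermitian dilation of $w-\Phi$. Here $\sigma=O(1)$, $v=O(N^{-1/2})$ and $R\le2\kappa\log N$. The choice $w=0$ gives $\|\Phi\|\le C$. A finite net of a bounded annulus then gives $\|(w-\Phi)^{-1}\|\le C$ for all $|w|\ge r$, and Cauchy's formula proves the claim. The same argument applies after deleting nodes. ∎

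It follows that $\|\Gamma_h\|\le Cr^{|h|}$, so lags beyond $L$ are negligible in all sums below. Given $\Phi$, each process we use is a moving average of the innovations with geometrically decaying coefficients. Cutting these averages at lag $L$ causes an error $O_\prec(N^{-c})$ for every $c$, and makes different windows independent. We therefore treat the windows as independent given $\Phi$.

Fix a node $i$. Let $\phi$ and $\psi$ be the $i$-th row and column of $\Phi$, written as column vectors with coordinate $i$ set to zero. Let $\Phi^{(i)}$ be $\Phi$ with row and column $i$ set to zero. Let $X^{(i)}$ be the stationary process driven by $\Phi^{(i)}$ and the innovations of the other nodes, with autocovariances $\Gamma_h^{(i)}$. Put
$$
x_t=X_{i,t},\qquad y_t=\phi'X^{(i)}_{t-1}+\epsilon_{i,t},\qquad b_0=e_i,\qquad b_s=(\Phi^{(i)})^{s-1}\psi\quad(s\ge1).
$$
With $f_0=\Phi_{ii}$ and $f_s=\phi'b_s$ for $s\ge1$, the recursion gives
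$$
X_t=X_t^{(i)}+\sum_{s\ge0}b_sx_{t-s},\qquad x_t=y_t+\sum_{s\ge0}f_sx_{t-1-s}.\tag{S.1}
$$

For a vector $a$ and a matrix $A$ independent of $\phi$,
$$
|\phi'a|\prec\kappa\|a\|,\qquad\Big|\phi'A\phi-\sum_{j\ne i}\mathcal S_{ij}A_{jj}\Big|\prec\kappa\|A\|,\tag{S.2}
$$
and the analogous bounds hold for $\psi$. Indeed, $\|\mathbb E\phi\|\le CN^{-1/2}$ and overwhelmingly $\|\phi\|\le C$, so we may centre $\phi$. The first bound is then Hoeffding's inequality. In the second, Bernstein's inequality controls the diagonal part. The off-diagonal part is a martingale in the coordinates of $\phi$, whose predictable coefficients form a vector of norm $O_\prec(\|A\|)$ by (T2). The martingale form of Hoeffding's inequality controls it.

In particular, $\|b_s\|\le Cr^s$ and $\sum_s|f_s|\prec\kappa$.

**Lemma S2.** *Uniformly in $i$, $j$ and $h$:*

*(a) $\|\Gamma_h-\Gamma_h^{(i)}\|_F\le C$ overwhelmingly;*

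*(b) $|(\Gamma_h)_{ij}-\delta_{h0}\delta_{ij}|\prec\kappa$, and the same holds in each system with one node deleted;*

*(c) for $h\ge0$, $\|e_i'(\Gamma_h-\delta_{h0}I)-\phi'\Gamma^{(i)}_{h-1}\|\prec\kappa$.*

*Proof.* Given $\Phi$, (S.1) shows that $X_t-X_t^{(i)}$ has bounded $L^2$ norm. Since $\Gamma_0$ and $\Gamma_0^{(i)}$ have bounded spectral norm, (a) follows.

The conditional $L^2$ norm of $x_t-y_t$ is $O_\prec(\kappa)$. By (S.2) and (a),
$$
(\Gamma_h)_{ii}=\sigma_{z_i}^2\delta_{h0}+\phi'\Gamma_h^{(i)}\phi+O_\prec(\kappa)=\sigma^2_{z_i}\delta_{h0}+\sum_j\mathcal S_{ij}(\Gamma_h)_{jj}+O_\prec(\kappa).
$$
The row sums of $\mathcal S$ equal $1-\sigma^2_{z_i}+O(\kappa)$ and are bounded away from one. Taking a maximum over $i$ proves (b) on the diagonal.

By (S.1),
$$
e_i'\Gamma_h=\mathbb E(x_{t+h}X_t^{(i)\prime}\mid\Phi)+\sum_{s\ge0}(\Gamma_{h+s})_{ii}b_s'.
$$
Replacing $x$ by $y$ in the first term, and using the diagonal case of (b) in the second, proves (c). The rest of (b) follows from (c), (S.2) and $\Gamma_{-h}=\Gamma_h'$. The proof is unchanged when one node is deleted at the outset. ∎

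### S1.3 Proof of Proposition 4.1

*Step 1: population autocovariances.* Fix $h\in\{0,1,2\}$ and put
$$
W=(\Gamma_h-\delta_{h0}I)^{\odot2}-\mathcal S\,\Gamma_{h-1}^{\odot2}.
$$
We show that $\|W\|\to0$ in probability. Define $W^{(i)}$ in the same way from $\Gamma^{(i)}$, with $I-e_ie_i'$ in place of $I$. Write $\Upsilon=\Gamma_{h-1}^{(i)}$ and
$$
w_i=(\Upsilon'\phi)^{\odot2}-\mathbb E_\phi(\Upsilon'\phi)^{\odot2},
$$
where $\mathbb E_\phi$ integrates over $\phi$ only.

The vector $\mathbb E_\phi(\Upsilon'\phi)^{\odot2}$ is within $C/N$ of row $i$ of $\mathcal S\Upsilon^{\odot2}$. The latter is within $C/N$ of row $i$ of $\mathcal S\Gamma_{h-1}^{\odot2}$, by Lemma S2(a) and $\mathcal S_{ij}\le C/N$. Lemma S2 therefore gives
$$
\|W'e_i-w_i\|\prec\kappa^2,\qquad\|w_i\|\prec\kappa,\qquad\|W-W^{(i)}\|_F\prec\kappa,\qquad\|W^{(i)}\|_F^2\prec N\kappa^2.
$$
Also $\|W\|\le C$ by (T1). Consequently
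$$
\|W\|^4\le\sum_i\|WW'e_i\|^2\le2\sum_i\|W^{(i)}w_i\|^2+O_\prec(N\kappa^4).
$$

For $u$ independent of $\phi$, the variable $u'w_i$ is the centred version of $\phi'\Upsilon\,\mathrm{diag}(u)\Upsilon'\phi$. The second and fourth moment bounds show that its variance over $\phi$ is $O_\prec(\kappa^2\|u\|^2/N)$. Summing over the rows $u$ of $W^{(i)}$ gives $\mathbb E_\phi\|W^{(i)}w_i\|^2\prec\kappa^4$. Since $N\kappa^4=N^{-4\delta}$, Markov's inequality proves that $\|W\|\to0$.

Thus $\Gamma_h^{\odot2}=\delta_{h0}I+\mathcal S\Gamma_{h-1}^{\odot2}+o_P(1)$ in spectral norm. The cases $h=0,1$ and the identity $\Gamma_{-1}=\Gamma_1'$ give
$$
\Gamma_0^{\odot2}=I+\mathcal S\Gamma_0^{\odot2}\mathcal S'+o_P(1).
$$
The powers of $\mathcal S$ decay geometrically, so this equation can be iterated. Using
$$
U=\sum_{s\ge1}(S\Pi)^s\Pi^{-1}(\Pi S')^s,\tag{S.3}
$$
we obtain $\Gamma_h^{\odot2}=\delta_{h0}I+Z\Theta_hZ'/N+o_P(1)$ for $|h|\le2$.

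*Step 2: sampling error.* Condition on a $\Phi$ satisfying Lemma S1. Write $\Gamma=\Gamma_{h-g}$ and $P_a=\hat\Gamma^a_{g,h}-\Gamma$. It suffices to show that $\mathbb E\|P_a\odot\Gamma\|$ and $\mathbb E\|P_a\odot P_b\|$ tend to zero uniformly in $a\ne b$.

Let $\Xi_1,\dots,\Xi_4$ be independent standard Gaussian $N\times n$ matrices, with rows $\xi_{1j},\dots,\xi_{4j}$. For any fixed matrix $A$,
$$
\mathbb E\|P_a\odot A\|\le Cn^{-1}\,\mathbb E\|(\Xi_1\Xi_2')\odot A\|.\tag{S.4}
$$
To see this, write $nP_a=\mathcal X\mathcal Y'-\mathbb E\mathcal X\mathcal Y'$ with $(\mathcal X,\mathcal Y)$ jointly Gaussian. By Jensen's inequality we may replace the mean by an independent copy $\tilde{\mathcal X}\tilde{\mathcal Y}'$. The difference is
$$
\tfrac12(\mathcal X+\tilde{\mathcal X})(\mathcal Y-\tilde{\mathcal Y})'+\tfrac12(\mathcal X-\tilde{\mathcal X})(\mathcal Y+\tilde{\mathcal Y})',
$$
and each term is distributed as $\mathcal X\tilde{\mathcal Y}'$. The covariances of $\mathrm{vec}\,\mathcal X$ and $\mathrm{vec}\,\tilde{\mathcal Y}$ are at most $CI$. Adding independent Gaussian noise to each and applying Jensen's inequality again gives (S.4).

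Given $\Xi_2$, the matrix $Y=(\Xi_1\Xi_2')\odot A$ is Gaussian with independent rows, and
$$
\|\mathbb EYY'\|=\max_i\sum_jA_{ij}^2\|\xi_{2j}\|^2,\qquad\mathbb EY'Y=(\Xi_2\Xi_2')\odot(A'A),\qquad v(Y)=\max_i\|\mathrm{diag}(A'e_i)\Xi_2\|.
$$
For $A=\Gamma$, both $\sigma(Y)$ and $v(Y)$ are at most $C\max_j\|\xi_{2j}\|$, by (T1). Then (T3) gives $\mathbb E\|P_a\odot\Gamma\|\le Cn^{-1/2}\log^{3/2}N\to0$.

For $P_a\odot P_b$, apply (S.4) twice, which leads to $A=\Xi_3\Xi_4'$ and a factor $n^{-2}$. Now
$$
\|\mathbb EYY'\|^{1/2}\le\max_j\|\xi_{2j}\|\max_i\|\xi_{3i}\|\,\|\Xi_4\|,\qquad v(Y)\le\max_{i,j}|A_{ij}|\,\|\Xi_2\|.
$$
Moreover $\mathbb EY'Y\preceq\|\Xi_3\|^2\mathcal K\mathcal K'$, where $\mathcal K$ is the $N\times n^2$ matrix with rows $\xi_{2j}\otimes\xi_{4j}$. Given $\Xi_4$, the matrix $\mathcal K$ is Gaussian, with
$$
\sigma(\mathcal K)^2=\max\{n\max_j\|\xi_{4j}\|^2,\|\Xi_4\|^2\},\qquad v(\mathcal K)=\max_j\|\xi_{4j}\|.
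$$
By (T3), $\mathbb E\|\mathcal K\|\le C(n+\sqrt N)\le Cn$. Applying (T3) to $Y$ now yields
$$
\mathbb E\|P_a\odot P_b\|\le Cn^{-2}\big(n\sqrt N+\sqrt{nN}\log^2N\big)\to0.\qquad∎
$$

### S1.4 A tail bound for one node

For fixed vectors $\alpha_{-1},\alpha_0,\alpha_1\in\mathbb R^K$, define
$$
\Lambda_i=\sum_h(H_h^\circ Z\alpha_h)_i,\qquad\lambda_k=\sum_he_k'\Theta_h\Pi\alpha_h,\qquad q(\alpha)=\sum_{g,h}\alpha_g'\Omega_{h-g}\alpha_h.
$$

**Lemma S3.** *Fix $u>0$ and $q>q(\alpha)$. There are events $\mathcal E$ with probability tending to one such that, for large $N$,*
$$
\max_i\mathbb P\big(\{|\Lambda_i-\lambda_{z_i}|>u\}\cap\mathcal E\big)\le\exp\{-u^2\tau/(4q)\}.
$$

*Proof.* The event $\mathcal E$ is the intersection of two kinds of event: one on which the norms in Proposition 4.1 are $o(1)$, and the overwhelming events used below, for all $i$.

Fix $i$ with $z_i=k$. Let $\mathcal X_h$ have columns $X^{(i)}_{t-h}$ for $t\in\bigcup_aI_a$. Let $\mathcal O$ be the map that sets the $m$ diagonal blocks of an $mn\times mn$ matrix to zero. Put $p=m(m-1)n^2\sim T^2$, $\mathsf D_h=\mathrm{diag}(Z\alpha_h)$, and
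$$
A=p^{-1}\mathcal O\Big(\sum_h\mathcal X_h'\mathsf D_h\mathcal X_h\Big).
$$
The matrix $A$ is independent of $\phi$, $\psi$ and the innovations of node $i$.

*Step 1: the design.* For any diagonal $\mathsf D$ with bounded entries,
$$
\|\mathcal X_h'\mathsf D\mathcal X_h-(\mathrm{tr}\,\mathsf D)I\|\prec N^{3/4}.\tag{S.5}
$$
Indeed, given $\Phi$, the mean of $\mathcal X_h'\mathsf D\mathcal X_h$ differs from $(\mathrm{tr}\,\mathsf D)I$ by $O_\prec(N\kappa)$, by Lemma S2(b) and the decay of $\Gamma_s^{(i)}$. For a unit vector $a$, the vector $\mathcal X_ha$ is Gaussian with covariance at most $CI$. The Hanson–Wright inequality and a net bound the fluctuation by $C\sqrt{NT}$.

The map $\mathcal O$ annihilates $I$ and at most doubles norms. Hence $\|A\|\prec N^{-1/4}$. Also $\|\mathcal X_h\|\le C\sqrt N$ overwhelmingly.

*Step 2: removing the feedback.* With $y=(y_t)_{t\in\bigcup_aI_a}$, we claim that
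$$
\Lambda_i=y'Ay+\psi'\mathsf D_{-1}\psi+O_\prec(N^{-\delta}).\tag{S.6}
$$
By definition, $\Lambda_i$ is the average over $a\ne b$ of $\sum_h\gamma_h^{a\prime}\mathsf D_h\gamma_h^b$. By (S.1),
$$
\gamma_h^a:=\frac1n\sum_{t\in I_a}x_t(X_{t-h}-x_{t-h}e_i)=\frac1n\sum_{t\in I_a}x_tX^{(i)}_{t-h}+\sum_{s\ge1}b_s\,\frac1n\sum_{t\in I_a}x_tx_{t-h-s}.
$$
Put $\tilde\gamma_h^a=n^{-1}\sum_{t\in I_a}y_tX_{t-h}^{(i)}$. Then $\|\tilde\gamma_h^a\|\prec\sqrt{N/n}\le N^{1/4}$. Since $|x_t-y_t|\prec\kappa$, the first term on the right differs from $\tilde\gamma_h^a$ by $O_\prec(\kappa N^{1/4})=O_\prec(N^{-\delta})$.

By Lemma S2(b) and the Hanson–Wright inequality, the last average equals $\delta_{h+s,0}+O_\prec(N^{-\delta})$. Therefore
$$
\gamma_h^a=\tilde\gamma_h^a+\delta_{h,-1}\psi+\beta_h^a,\qquad\|\beta_h^a\|\prec N^{-\delta}.
$$

Given $\Phi$, the vector $\beta_h^a$ is independent of window $b$. Any vector $w$ with this independence satisfies $|w'\gamma_h^b|+|w'\tilde\gamma_h^b|\prec\|w\|$, because each summand is a product of Gaussians with bounded variances after division by $\|w\|$. Thus all terms containing a $\beta$ are $O_\prec(N^{-\delta})$. Finally, $\psi$ is independent of $\tilde\gamma^b_h$, so (S.2) gives $|\psi'\mathsf D_h\tilde\gamma_h^b|\prec\kappa N^{1/4}$. This proves (S.6).

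*Step 3: mean and variance.* The entries of $Z'H_{g,h}Z/N$ are inner products of matrices of the form $(Np)^{-1/2}\mathcal O(\mathcal X'\mathsf D\mathcal X)$, built from the full process. On $\mathcal E$ these matrices have bounded Frobenius norm, by Proposition 4.1. Deleting node $i$ changes $\mathcal X$ by $O_\prec(\sqrt T)$ in Frobenius norm, by (S.1), and so changes these matrices by $O_\prec(T^{-1/2})$.

Hence on $\mathcal E$, uniformly in $i$, the statistics of the deleted system satisfy $Z'H^{(i)}_{g,h}Z/N\to\Omega_{h-g}$. Expanding the traces gives
$$
\|A\|_F^2=\frac{q(\alpha)+o(1)}\tau,\qquad\mathrm{tr}\{A\mathcal X_1'\mathrm{diag}(\mathcal S'e_i)\mathcal X_1\}=\sum_he_k'S\Omega_{h-1}\alpha_h+o(1).\tag{S.7}
$$
By (S.2), $\psi'\mathsf D_{-1}\psi=e_k'S'\Pi\alpha_{-1}+o(1)$. The Lyapunov equation gives
$$
\Theta_1\Pi=S\Omega,\qquad\Theta_0\Pi=S\Omega_{-1}=U\Pi,\qquad\Theta_{-1}\Pi=S'\Pi+S\Omega_{-2}=S'\Pi+U\Pi S'\Pi.\tag{S.8}
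$$
So the trace in (S.7) and $\psi'\mathsf D_{-1}\psi$ add up to $\lambda_k+o(1)$.

*Step 4: the tail.* Condition on the deleted system. Write $y=\mathcal X_1'\mathbb E\phi+Pw$, where $P=(I\,|\,N^{-1/2}\mathcal X_1')$ and $w$ stacks the innovations of node $i$ and $\sqrt N(\phi-\mathbb E\phi)$. Truncate the innovations symmetrically at $\log N$.

The coordinates of $w$ are independent and centred, with bounded variances. They are bounded by $\bar w=CN^{1/4-\delta}\log N$. By (S.5), $\|P\|\le C$ and $\mathrm{Cov}(Pw)=I+O_\prec(N^{-1/4})$. Since $\|\mathcal X_1'\mathbb E\phi\|\le C$, the terms of $y'Ay$ containing $\mathbb E\phi$ are $O_\prec(\bar w\|A\|)=O_\prec(N^{-\delta})$.

It remains to study $w'\tilde Aw$, where $\tilde A=P'AP$. Its mean is the trace in (S.7), up to $o(1)$. At innovation coordinates, $\tilde A_{jj}=0$ and row $j$ of $\tilde A$ has norm $O_\prec(N^{-1/4})$. At the other coordinates, column $j$ of $P$ has norm $O_\prec(N^{-1/4})$. There $|\tilde A_{jj}|\prec N^{-3/4}$, and row $j$ has norm $O_\prec(N^{-1/2})$.

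By Bernstein's inequality, the diagonal part of $w'\tilde Aw$ is within $O_\prec(N^{-\delta})$ of its mean. The off-diagonal part is the martingale $2\sum_jw_j(\tilde A_<w)_j$, where $\tilde A_<$ is the strictly lower triangular part. Hoeffding's inequality and the row bounds give predictable bounds of size $O_\prec(N^{-\delta})$ on its increments.

Its predictable variation is $4\|\mathrm{Cov}(w)^{1/2}\tilde A_<w\|^2$, whose mean is at most $\{2+o(1)\}\|A\|_F^2$. By (T2) and (T5), the square root of this variation exceeds the square root of its mean by at most $O_\prec(N^{-\delta})$. On $\mathcal E$ the variation is therefore at most $\{2q(\alpha)+o(1)\}/\tau$.

Stop the martingale before the predictable bound on an increment exceeds $N^{-\delta/2}$, and apply (T6). Since $\tau N^{-\delta/2}\to0$ and $q>q(\alpha)$, the lemma follows. ∎

### S1.5 Proof of Theorem 5.1(i)

It suffices to treat $T\le\sqrt N\log N$, because the bound at the upper end of this range already gives exact recovery.

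*Step 1: initialisation.* By Proposition 4.1, the rank-$K$ truncation of $(H_1\,|\,H_{-1})$ is within $o_P(1)$, in Frobenius norm, of $Z(\Theta_1Z'\,|\,\Theta_1'Z')/N$.

The rows of this limit take $K$ values, separated by at least $cN^{-1/2}$ for some $c>0$. Otherwise some $v=e_k-e_l\ne0$ would satisfy $v'\Theta_1=0$ and $\Theta_1v=0$. Since $\Theta_1=S\Omega\Pi^{-1}=S+S\Pi S\Omega S'$, these equations force $S'v=0$ and then $Sv=0$, contradicting $D>0$.

The fitted rows of a constant-factor $K$-means solution are also within $o_P(1)$ of the limit in Frobenius norm. Hence, after relabelling, all but $o_P(N)$ initial labels are correct. Proposition 4.1 then gives $\hat\Pi\to\Pi$, $\hat\Omega\to\Omega$ and $\hat S\to S$ in probability.

*Step 2: oracle scores.* Let $Y_{ik}$ be the score in (1), computed with the true $Z,S,V,G$. Suppose that $z_i=k$, and put $v=e_k-e_l$. Then $Y_{ik}-Y_{il}=\Lambda_i-(G_{kk}-G_{ll})/2$, where
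$$
\alpha_1=S'v,\qquad\alpha_0=-Vv,\qquad\alpha_{-1}=Sv.
$$
By (S.8), $\lambda_k=e_k'Gv$. The score difference is therefore centred at $v'Gv/2$.

To compute $q(\alpha)$, consider the stationary $K$-dimensional VAR $F_{t+1}=\Pi SF_t+\omega_{t+1}$ with $\mathrm{Cov}(\omega_t)=\Pi$. Its autocovariances are $\Omega_h$. Hence $q(\alpha)$ is the variance of
$$
\sum_h\alpha_h'F_{t-h}=v'SF_{t-1}+v'S'\omega_{t+1},
$$
which equals $v'Uv+v'Vv=v'Gv$.

Call node $i$ *bad* if $Y_{iz_i}-Y_{il}<\eta D/8$ for some $l\ne z_i$, or if row $i$ of some $H_h^\circ Z$ has norm above a large constant $C_0$. For the first condition, apply Lemma S3 with $u=(1-\eta/4)v'Gv/2$. For the second, apply it to each coordinate. On an event of probability tending to one, the expected number of bad nodes is at most $CNe^{-(1-\eta/2)\theta}$. By Markov's inequality, their number $n_{\rm bad}$ is at most $\frac12Ne^{-(1-\eta)\theta}$ with probability tending to one.

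*Step 3: contraction.* By Proposition 4.1, $H_h^\circ=Z\Theta_hZ'/N+\Delta_h$ with $\|\Delta_h\|=o_P(1)$. Work on an event, of probability tending to one, on which this error and the errors in Step 1 are bounded by deterministic sequences tending to zero.

Suppose that the current labels contain $\nu=o(N)$ errors. Each row of $Z\Theta_hZ'(\hat Z-Z)/N$ is $O(\nu/N)=o(1)$, and $\|\Delta_h(\hat Z-Z)\|_F^2\le2\nu\|\Delta_h\|^2$. At a node that is not bad, estimating the parameters changes the scores by $o(1)$.

Such a node can therefore be misclassified only if its row of some $\Delta_h(\hat Z-Z)$ exceeds a fixed positive constant in norm. For large $N$ there are at most $\nu/4$ such rows. The next iterate thus has at most $n_{\rm bad}+\nu/4$ errors, which is again $o(N)$.

After $\lceil\log N\rceil$ steps there are at most $\frac43n_{\rm bad}+N4^{-\log N}$ errors. The last term tends to zero and the count is an integer, so it is at most $2n_{\rm bad}$. ∎

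### S1.6 Proof of Theorem 5.1(ii)

Start the recursion from $X_1\sim\mathcal N(0,I)$, independently of $(z,\Phi)$, and run it for $T+L$ steps. By Lemma S1, the conditional covariance of $X_{L+1}$ differs from $\Gamma_0\succeq\Sigma$ by $O(r^{2L})$. The last $T$ observations, jointly with $(z,\Phi)$, are therefore within $o(1)$ in total variation of a stationary sample. It suffices to prove the result when the whole path is observed. We rename its length $T$, which changes $\theta$ by a factor $1+o(1)$.

*Step 1: the likelihood.* Let $x_i\in\mathbb R^T$ now denote the path of node $i$. Let $J$ be the lag matrix, so that $(Jx)_1=0$ and $(Jx)_t=x_{t-1}$, and put $\mathcal J(A)=JAJ'$. For $c\in[K]$ define $\hat\pi_c=N_c/N$ and
$$
\hat Q_c=\frac1{N_c}\sum_{i:z_i=c}x_ix_i',\qquad Q_c=I+\sum_{c'}S_{cc'}\,\mathcal J(\hat\pi_{c'}\hat Q_{c'}-\pi_{c'}I).\tag{S.9}
$$
For fixed data, the density given $\Phi$ factorises over the rows of $\Phi$. Integrating out each Gaussian row shows that the density of the data given $z$ is
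$$
p_z(X)=\prod_i\varphi(x_i;Q_{z_i}),
$$
where $\varphi(\cdot\,;Q)$ is the $\mathcal N(0,Q)$ density.

Let $Q_c=R_cR_c'$ be the Cholesky factorisation. The leading $t\times t$ block of $R_c$ depends only on $X_1,\dots,X_{t-1}$. The change of variables $\xi_i=R_{z_i}^{-1}x_i$ is therefore triangular in time, and the $\xi_i$ are independent $\mathcal N(0,I_T)$ vectors. Put $W_c=N_c^{-1}\sum_{z_i=c}\xi_i\xi_i'-I$. Then
$$
\hat Q_c=R_c(I+W_c)R_c'.\tag{S.10}
$$
By induction on time, (S.9) and (S.10) determine all the $Q_c$, $R_c$ and $\hat Q_c$ from $(W_c)_{c\in[K]}$.

*Step 2: linearisation.* Let $\zeta=\sqrt{T/N}$. The remaining statements hold with probability tending to one, uniformly in $i$.

We have $\|W_c\|=O(\zeta)$. From (S.10), $\|\hat Q_c-Q_c\|\le C\zeta\|Q_c\|$. The row sums of $S\Pi$ are below one, so taking maxima over $c$ in (S.9) gives
$$
\|Q_c-I\|+\|\hat Q_c-I\|=O(\zeta).\tag{S.11}
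$$
Writing $R_c=I+Y$ gives $Y+Y'=Q_c-I-YY'$. By (T2), $\|Y\|\le C\log N(\zeta+\|Y\|^2)$. Continuity of the Cholesky factor along the segment from $I$ to $Q_c$ then yields $\|R_c-I\|=O(\zeta\log N)$.

Write $A\approx B$ if $\|A-B\|=O(\zeta^2\log^2N)$. Since $T\zeta^2=\tau$, such a difference has Frobenius norm $o(1)$. Its inner product with any matrix of norm $O(\zeta)$ is also $o(1)$. Equations (S.9) and (S.10) give
$$
\hat Q_c-Q_c\approx W_c,\qquad Q_c-I\approx\sum_{s\ge1}\sum_{c'}\{(S\Pi)^s\}_{cc'}\,\mathcal J^s(W_{c'}).\tag{S.12}
$$
For fixed $s,s'\ge0$,
$$
\langle\mathcal J^s(W_c),\mathcal J^{s'}(W_{c'})\rangle=\tau\{\delta_{ss'}\delta_{cc'}/\pi_c+o_P(1)\}.\tag{S.13}
$$
The mean is a direct Wishart computation, and the Gaussian Poincaré inequality bounds the variance by $O(\tau/N)$. Also $\mathrm{tr}\,\mathcal J^s(W_c)$ is centred with variance $O(\zeta^2)$. The coefficients in (S.12) decay geometrically, so these facts can be applied term by term.

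*Step 3: changing one label.* Let $k\ne l$ attain the minimum defining $D$, and put $v=e_l-e_k$. For a node with $z_i=k$, let $z^i$ be $z$ with that label changed to $l$. This replaces $Q_c$ by $Q_c+d_c(Jx_i)(Jx_i)'$, where $d_c=(Sv)_c/N$.

Put $q_c=(Jx_i)'Q_c^{-1}Jx_i$, which is $\{1+o(1)\}T$. By the rank-one update formulae, the change in the covariances alone contributes
$$
\sum_c\frac{N_c}2\left\{-\log(1+d_cq_c)+\frac{d_cq_c+d_c(Jx_i)'(R_c')^{-1}W_cR_c^{-1}Jx_i}{1+d_cq_c}\right\}
$$
to $\log\{p_{z^i}(X)/p_z(X)\}$. Since $d_cq_c=O(\zeta^2)$, this equals
$$
-\frac\tau4v'Vv+\frac12x_i'J'FJx_i+o(\tau),\qquad F=\sum_c\hat\pi_c(Sv)_c(R_c')^{-1}W_cR_c^{-1}.
$$

The remaining contribution comes from evaluating $x_i$ under the updated $Q_l$ instead of the updated $Q_k$. Here the updates can be dropped at a cost $o(\tau)$, because $(Jx_i)'Q_c^{-1}x_i=o(T)$. Thus
$$
\log\frac{p_{z^i}(X)}{p_z(X)}=x_i'\mathcal Mx_i+\frac12\log\det(Q_kQ_l^{-1})-\frac\tau4v'Vv+o(\tau),\tag{S.14}
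$$
where $\mathcal M=\frac12(Q_k^{-1}-Q_l^{-1}+J'FJ)$ does not depend on $i$.

We have $2\mathcal M\approx Q_l-Q_k+\sum_c\pi_c(Sv)_cJ'W_cJ$. Equations (S.3), (S.12) and (S.13) give
$$
\|Q_l-Q_k\|_F^2=\{v'Uv+o(1)\}\tau,\qquad\|\mathcal M\|_F^2=\{D/4+o(1)\}\tau,\qquad\|\mathcal M\|=O(\zeta).
$$
Next, with $\mathrm{KL}$ denoting Kullback–Leibler divergence,
$$
\begin{aligned}
\mathrm{tr}(\mathcal M\hat Q_k)+\tfrac12\log\det(Q_kQ_l^{-1})={}&-\mathrm{KL}\{\mathcal N(0,Q_k)\,\|\,\mathcal N(0,Q_l)\}+\tfrac12\langle Q_k^{-1}-Q_l^{-1},\hat Q_k-Q_k\rangle\\
&+\tfrac12\langle F,\mathcal J(\hat Q_k-I)\rangle+\tfrac12\langle F,JJ'\rangle.
\end{aligned}
$$
The divergence is $\{1/4+o(1)\}\|Q_l-Q_k\|_F^2$. The next two terms pair different lags, so they are $o(\tau)$ by (S.13). The last term is $\frac12\mathrm{tr}F+O(\zeta)$. It is also $o(\tau)$, because
$$
\mathrm{tr}\{(R_c')^{-1}W_cR_c^{-1}\}=\mathrm{tr}\,W_c-\langle W_c,Q_c-I\rangle+o(1).
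$$
Therefore (S.14) becomes
$$
\log\frac{p_{z^i}(X)}{p_z(X)}=x_i'\mathcal Mx_i-\mathrm{tr}(\mathcal M\hat Q_k)-\frac{D\tau}4+o(\tau).\tag{S.15}
$$

*Step 4: many nodes prefer the wrong label.* Let $g_i$, for $z_i=k$, be independent $\mathcal N(0,I_T)$ vectors, independent of the $W_c$. Put
$$
u_i=\Big(N_k^{-1}\sum_{z_j=k}g_jg_j'\Big)^{-1/2}g_i.
$$
By the polar decomposition of a Gaussian matrix, we may realise $x_i$ as $Pu_i$, where $P=R_k(I+W_k)^{1/2}$.

The matrix $\mathcal M_1=P'\mathcal MP\approx\mathcal M$ is independent of the $g_i$, and $\mathrm{tr}\,\mathcal M_1=\mathrm{tr}(\mathcal M\hat Q_k)$. By the linear expansion of $\mathcal M$, this trace is $O(\tau\log^2N)$.

We now replace $u_i$ by $g_i$. Put $a_\pm=\zeta^{-1/2}(u_i-g_i)\pm\zeta^{1/2}(u_i+g_i)$. Then
$$
u_i'\mathcal M_1u_i-g_i'\mathcal M_1g_i=\tfrac14(a_+'\mathcal M_1a_+-a_-'\mathcal M_1a_-).
$$
Each $a_\pm$ is spherically symmetric, is independent of $\mathcal M_1$, and has squared norm $O(\zeta T)$. Write it as its norm times a normalised Gaussian vector. The Hanson–Wright inequality then bounds the difference, uniformly in $i$, by
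$$
C\zeta\big(|\mathrm{tr}\,\mathcal M_1|+\|\mathcal M_1\|_F\log N\big)=o(1).
$$

Given the $W_c$, the variables $g_i'\mathcal M_1g_i-\mathrm{tr}\,\mathcal M_1$ are independent and identically distributed. For each fixed real $s$, their log moment generating function is
$$
s^2\|\mathcal M_1\|_F^2\{1+O(\zeta)\}=\{s^2D/4+o(1)\}\tau.
$$
By the Gärtner–Ellis theorem, each exceeds $y\tau$ with probability $\exp[-\{y^2/D+o(1)\}\tau]$, for fixed $y>0$. At $y=D/4$ the exponent is $\theta$.

Choose $\eta'\in(0,\eta)$ so that $n_*=Ne^{-(1+\eta')\theta}\to\infty$, which is possible because $\limsup\theta/\log N<1$. Take $y$ slightly above $D/4$. Binomial concentration and (S.15) show that, with probability tending to one, at least $n_*$ nodes have $z_i=k$ and $p_{z^i}(X)\ge p_z(X)$. Call $(z,X)$ *ambiguous* in this case.

*Step 5: counting.* Put $\nu=Ne^{-(1+\eta)\theta}$. Fix $X$ and one of the $K!$ relabellings of the estimate $\tilde z$. Let $\mathcal B$ be the set of $z$ such that $(z,X)$ is ambiguous and $z$ differs from $\tilde z$ in at most $\nu$ places.

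Each $z\in\mathcal B$ has at least $n_*-\nu$ nodes $i$ with $z_i=\tilde z_i=k$ and $p_{z^i}(X)\ge p_z(X)$. For each of them, the posterior mass of $z^i$ is at least $\pi_l/\pi_k$ times that of $z$.

Any label vector arises as such a $z^i$ from at most $\nu+1$ pairs $(z,i)$, since $i$ must be one of its disagreements with $\tilde z$. Summing posterior masses gives
$$
\mathbb P(z\in\mathcal B\mid X)\le\frac{\pi_k}{\pi_l}\cdot\frac{\nu+1}{n_*-\nu}\to0.
$$
A union bound over relabellings, together with Step 4, proves the result. ∎

### S1.7 Proof of Proposition 5.3

Use the path of length $T+L$ from Section S1.6. The derivation of (S.11) needs only $T+L=o(N)$.

(i) Given $z$ and the data, the rows of $\Phi$ are independent Gaussian vectors. Each posterior covariance is the prior covariance minus a positive semi-definite matrix of rank at most $T+L$ and norm at most $C/N$. The posterior covariance of $\mathrm{vec}\,\Phi$ therefore has norm $O(1/N)$ and trace $\{1+o(1)\}N\pi'S\pi$.

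By Anderson's inequality and Gaussian concentration, $\|\hat\Phi-\Phi\|_F^2$ is at least $\{1-o_P(1)\}$ times this trace. Finally, $\|\Phi\|_F^2=\{1+o_P(1)\}N\pi'S\pi$.

(ii) Let $\mathcal X$ be the $N\times T$ matrix of the last $T$ observations. Then $\hat U=\mathcal XO\Lambda^{-1/2}$, where $O$ and $\Lambda$ contain the leading eigenvectors and eigenvalues of $\mathcal X'\mathcal X$. By (S.11), the block $\hat U_c$ belonging to community $c$ satisfies $\hat U_c'\hat U_c\to\pi_cI_d$ in probability.

The density $p_z$ is invariant under separate rotations of the nodes within each community, and these rotations preserve $\mathcal X'\mathcal X$. We may therefore realise
$$
\hat U_c=\Xi_c(\Xi_c'\Xi_c)^{-1/2}(\hat U_c'\hat U_c)^{1/2},
$$
where $\Xi_c$ is the corresponding block of a standard Gaussian matrix $\Xi$ independent of $z$. Since $\Xi_c'\Xi_c/N\to\pi_cI_d$, the claim follows. ∎
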